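\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\SL{\operatorname{SL}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\newcommand{\GaG}{\Gamma\backslash G}
\newcommand{\ve}{\boldsymbol e_1}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cE}{\mathcal E}
\newcommand{\smatr}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}
\title[The Rankin--Selberg problem for noncongruence groups]{The Rankin--Selberg problem for noncongruence groups and twisted horocycle integrals}
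\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We obtain a power saving over the error term $O(X^{2/3+\epsilon})$ of Good and Bernstein--Reznikov for the mean square of the Fourier coefficients of a cusp form. The result holds at each individual cusp of every finite index subgroup of $\SL(2,\ZZ)$, and for infinitely many non-arithmetic lattices. The proof rests on a sixth moment bound and a quadrilinear estimate for twisted horocycle integrals.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $\Gamma<G=\SL(2,\RR)$ be a non-cocompact lattice containing $-I$, conjugated so that $\infty$ is a cusp with stabilizer $\pm\smatr1\ZZ01$. Let $f\neq0$ be a holomorphic cusp form for $\Gamma$ of even weight $k\geq4$, or a Maass cusp form for $\Gamma$. Writing $e(x)=e^{2\pi ix}$, we normalize its Fourier coefficients by
\[
f(z)=\sum_{m\geq1}c_m m^{\frac{k-1}2}e(mz)\qquad\text{or}\qquad f(x+iy)=\sum_{m\neq0}c_m\sqrt y\,K_\nu(2\pi|m|y)e(mx),
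\]
respectively, with $c_m=0$ for $m<0$ in the first case. This article concerns the sum $A(X)$, and its generating series $L_f(s)$, given by
\[
A(X)=\sum_{0<|m|\leq X}|c_m|^2,\qquad L_f(s)=\sum_{m\neq0}\frac{|c_m|^2}{|m|^s}\quad(\Re(s)>1).
\]
One has $A(X)\ll X$. By the Rankin--Selberg method, $L_f$ continues meromorphically, and its only singularities in $\Re(s)\geq\frac12$ are finitely many simple poles in $(\frac12,1]$. We let $C_f>0$ be the residue at $s=1$, and put
\[
\cM(X)=\sum_{1/2<s_j\leq1}\operatorname{Res}_{s=s_j}\frac{L_f(s)X^s}s,\qquad\Delta(X)=A(X)-\cM(X).
\]
The \emph{Rankin--Selberg problem} for $\Gamma$ is to estimate $\Delta(X)$. The work of Good \cite{Good} on holomorphic forms, and of Bernstein and Reznikov \cite{BR} on Maass forms, gives
\begin{equation}\label{good}
\Delta(X)\ll_{f,\epsilon}X^{\frac23+\epsilon}.
\end{equation}
We shall lower this exponent under a condition on the orbit of the column vector $\ve=(1,0)^{\mathsf T}$. Throughout, $\eta=10^{-11}$.

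\begin{defn}
The lattice $\Gamma$ has \emph{small denominators} if for every $T\geq1$ there is a positive integer $D\ll_\Gamma T^\eta$ such that $D\vv\in\ZZ^2$ for all $\vv\in\Gamma\ve$ with $|\vv|\leq T$.
\end{defn}

\begin{thm}\label{thm1}
Suppose that $\Gamma$ has small denominators, and let $\delta=10^{-13}$. Then for $X\geq1$,
\[
\sum_{0<|m|\leq X}|c_m|^2=\cM(X)+O_{\Gamma,f}\big(X^{\frac23-\delta}\big).
\]
\end{thm}

Any cusp of a finite index subgroup of $\SL(2,\ZZ)$ can be moved to $\infty$ by an element of $\SL(2,\ZZ)$. If it has width $w$, the conjugation which rescales the width to one sends $\smatr abcd$ to $\smatr a{b/w}{cw}d$. First columns therefore stay integral, and we obtain:

\begin{cor}\label{cor1}
The conclusion of Theorem \ref{thm1} holds at each cusp of each finite index subgroup of $\SL(2,\ZZ)$. In particular, $A(X+Y)-A(X)\sim C_fY$ as $X\to\infty$, uniformly for $X^{\frac23-\frac\delta2}\leq Y\leq X$.
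\end{cor}

The hypothesis of Theorem \ref{thm1} does not force arithmeticity. In Appendix \ref{AppB} we prove the following.

\begin{prop}\label{examples}
There are infinitely many pairwise non-conjugate, non-arithmetic lattices with small denominators.
\end{prop}

\begin{remark}
For congruence subgroups, Rankin \cite{Rankin} and Selberg \cite{Sel40} proved $\Delta(X)\ll X^{3/5}$, and Huang \cite{Huang} has lowered this exponent for Hecke eigenforms on $\SL(2,\ZZ)$. These arguments need an explicit description of the Eisenstein series in terms of Dirichlet $L$-functions. Selberg \cite{Sel65} observed that for any finite index subgroup, one may apply the classical method to the sum of the $\SL(2,\ZZ)$-translates of $y^k|f|^2$. This gives $c_m\ll|m|^{3/10}$, and an asymptotic formula for the \emph{total} of the mean squares at all cusps. It does not show how the total is divided between the cusps. To our knowledge, \eqref{good} has remained the best error term at a single cusp of a general noncongruence subgroup, as well as for non-arithmetic lattices. Earlier estimates for Maass forms on general lattices are due to Sarnak \cite{Sarnak} and Petridis \cite{Petridis}.
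\end{remark}

\begin{remark}
We do not improve \eqref{good} for all lattices. For instance, Theorem \ref{thm1} says nothing about the non-arithmetic Hecke triangle groups. No effort has been made to optimize $\eta$ or $\delta$.
\end{remark}

\begin{remark}
The bound \eqref{good} comes from applying Plancherel's theorem to a product of two vectors in the representation generated by $f$. This controls $A(X)$ at all scales above $X^{2/3}$. To pass that scale we prove Theorem \ref{thm2}, which concerns arbitrary bounded Lipschitz functions on $\GaG$. Its proof amounts to finding cancellation in the average, over a closed horocycle of length $X$, of a product $\Psi$ of two twisted horocycle integrals of length about $X^{1/3}$.

We replace $\Psi$ by an average of its translates along the horocycle and apply the Cauchy--Schwarz inequality. The horocycle meets a small transversal in a piece of $\Gamma\ve$, which positivity now lets us enlarge to a piece of a Euclidean lattice. This is the only use of small denominators. By Poisson summation, it remains to show that the product of two different translates of $\Psi$ has no large Fourier coefficient along the transversal.
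\end{remark}

\begin{remark}
Twisted horocycle integrals were applied to Fourier coefficients by Venkatesh \cite{Venk} and by Flaminio, Forni and Tanis \cite{FFT}. Our sixth moment bound for them (Lemma \ref{L6}) plays the part of the $L^4$-bounds in \cite{BR,BR10}. It is derived from the decoupling theorem of Bourgain and Demeter \cite{BD}, by an iteration in the spirit of Pramanik and Seeger \cite{PS}. The quadrilinear estimate (Proposition \ref{quad}) follows ideas of Christ \cite{Christ} and of Christ, Durcik and Roos \cite{CDR}, and uses the rectangle argument of Carbery, Christ and Wright \cite{CCW}. The main theorem of \cite{Christ} does not apply here, since linear and quadratic phases are resonant for our form.
\end{remark}

\section{Twisted horocycle integrals}

\subsection{Preliminaries}
Let $n_s=\smatr1s01$ and $a_y=\smatr{\sqrt y}00{1/\sqrt y}$, and let $\|g\|$ denote the operator norm. We write $\mu$ for the invariant probability measure on $\GaG$ and $\|\cdot\|_q$ for the norm in $L^q(\mu)$. Functions on $\GaG$ are regarded as $\Gamma$-invariant functions on $G$. The height $\cY(g)=\min_{\gamma\in\Gamma}\|\gamma g\|$ satisfies
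\begin{equation}\label{height}
\mu\{\cY>Z\}\ll Z^{-2},
\end{equation}
because $2\log\|g\|$ is the hyperbolic distance from $i$ to $g\cdot i$.

The Fourier transform is $\widehat w(\xi)=\int w(x)e(-x\cdot\xi)\,dx$. We fix an even Schwartz function $\varphi$ on $\RR$ such that $\widehat\varphi=1$ on $[-1,1]$ and $\widehat\varphi=0$ outside $[-2,2]$. The symbol $\epsilon$ denotes an arbitrarily small positive number, which may change from line to line.

In this section and in Section \ref{mainsec}, $\phi$ is a function on $\GaG$ satisfying
\begin{equation}\label{lip}
|\phi(g)|\leq C_\phi,\qquad|\phi(gg')-\phi(g)|\leq C_\phi\|g'-I\|\qquad\forall g,g'\in G.
\end{equation}
Implied constants may depend on $\Gamma$, $C_\phi$ and $\epsilon$. For $K\geq1$ and $w\in L^1(\RR)$, define
\[
u_g(\sigma)=K^{1/2}\phi(gn_\sigma a_{1/K})e(-K\sigma),\qquad F_w(g)=\int_\RR u_g(\sigma)w(\sigma)\,d\sigma.
\]
Since $n_\sigma a_{1/K}=a_{1/K}n_{K\sigma}$, this is a twisted horocycle integral based at $ga_{1/K}$.

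\subsection{A local model}
For $p=(p_1,p_2)\in\RR^2$, let $e_p(\sigma)=e(p_1\sigma+p_2\sigma^2)$. When $|p|\leq K$, we also put
\[
b(p)=\begin{pmatrix}\alpha&0\\\beta&\alpha^{-1}\end{pmatrix},\qquad\alpha=1+\frac{p_1}{2K},\quad\beta=-\frac{p_2}K.
\]
The next lemma shows that, transversally to the horocycle flow, $F_w$ behaves like the Fourier transform of a measure on a parabola.

\begin{lem}\label{model}
Let $B\geq1$, and let $w$ be supported in $[-B,B]$ with total variation $O(1)$. If $|p|B\leq K/10$, then
\[
F_w(gb(p))=F_{we_p}(g)+O\big(K^{-1/2}(1+|p|)^2B^4\big)\qquad\forall g\in G.
\]
\end{lem}
\begin{proof}
Put $j=\alpha^{-1}+\beta\sigma$ and $\sigma'=\alpha\sigma/j$. Multiplying out gives
\[
b(p)n_\sigma a_{1/K}=n_{\sigma'}a_{1/K}\smatr{1/j}0{\beta/K}j,
\]
and the last matrix is $I+O(|p|B/K)$. Moreover $\sigma=\sigma'/(\alpha^2-\alpha\beta\sigma')$, so that
\[
-K\sigma=-K\sigma'+p_1\sigma'+p_2\sigma'^2+O\Big(\frac{|p|^2B^3}K\Big),\qquad\frac{d\sigma}{d\sigma'}=1+O\Big(\frac{|p|B}K\Big).
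\]
Since $\sigma-\sigma'\ll|p|B^2/K$, we also have $\int|w(\sigma)-w(\sigma')|\,d\sigma'\ll|p|B^2/K$. The lemma follows from \eqref{lip} on changing variables from $\sigma$ to $\sigma'$.
\end{proof}

\subsection{The sixth moment}
We use the decoupling theorem for the parabola in the following form (see \cite{BD,BDguide}). For $u\in L^1([0,1])$ and an interval $J\subset[0,1]$, let $E_Ju(p)=\int_Ju\,e_p\,d\sigma$. If $N$ is a power of two and $J$ runs over the $N$ dyadic intervals of length $1/N$, then
\begin{equation}\label{dec}
\|E_{[0,1]}u\|_{L^6(|p|\leq N^2)}\ll_\epsilon N^\epsilon\Big(\sum_J\|E_Ju\|^2_{L^6((1+|p|/N^2)^{-100}dp)}\Big)^{1/2}.
\end{equation}

\begin{lem}\label{L6}
Uniformly for $T>0$ and $\frac12\leq\theta\leq2$,
\[
\Big\|\int_0^T\phi(\,\cdot\,n_s)e(-\theta s)\,ds\Big\|_6\ll T^{\frac12+\epsilon}.
\]
\end{lem}
\begin{proof}
Replacing $\phi$ by $\phi(\,\cdot\,a_\theta)$, we may assume that $\theta=1$. Denote the left-hand side by $\mathcal I(T)$. Let $K\geq1$, and let $J\subset[0,1]$ be an interval. By Lemma \ref{model} and the invariance of $\mu$,
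\begin{equation}\label{Jp}
K^{1/2}\|F_{1_Je_p}\|_6=\mathcal I(K|J|)+O\big((1+|p|)^2\big)\qquad\forall p\in\RR^2.
\end{equation}
(For $|p|>K/10$ this holds trivially, both main terms being $O(K)$.) Apply \eqref{dec} to $u_g$, take $L^6$-norms in $g$, and use Minkowski's inequality. Inserting \eqref{Jp} on both sides gives
\[
\mathcal I(K)\leq C_\epsilon N^{\frac12+\epsilon}\big(\mathcal I(K/N)+N^4\big).
\]
Now fix $N$ so large that $C_\epsilon\leq N^\epsilon$, and iterate until the argument is at most one. As $\mathcal I(T)\ll T$, this yields $\mathcal I(T)\ll T^{1/2+2\epsilon}$ for all $T>0$.
\end{proof}

We call $w$ \emph{adapted to the scale} $r\in(0,1]$ if $w(\sigma)=W((\sigma-\sigma_0)/r)$ for some $\sigma_0\in\RR$, where $|W(t)|+|W'(t)|\ll(1+|t|)^{-3}$. Lemma \ref{L6} and integration by parts give:

\begin{cor}\label{adapted}
If $w$ is adapted to the scale $r$ and $|\tau|\leq K/2$, then the function $g\mapsto\int u_g(\sigma)w(\sigma)e(-\tau\sigma)\,d\sigma$ has $L^6$-norm $O(K^\epsilon r^{1/2})$.
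\end{cor}

\subsection{Correlations along closed horocycles}
The curve $s\mapsto\Gamma a_{1/X}n_s$ is a closed horocycle of length $X$. Let
\[
\mathcal C_X(t)=\frac1X\int_0^X\phi(a_{1/X}n_{s+t})\overline{\phi(a_{1/X}n_s)}\,ds.
\]
Our main estimate is the following.

\begin{thm}\label{thm2}
Suppose that $\Gamma$ has small denominators and that $\phi$ satisfies \eqref{lip}. Let $\omega$ be smooth and supported in $1\leq|t|\leq4$. If $K\geq1$ and $K^{3-\eta}\leq X\leq K^{3+\eta}$, then
\[
\int_\RR\mathcal C_X(t)e(-t)\,\omega(t/K)\,dt\ll K^{-\eta}.
\]
The implied constant depends on $\omega$ only through bounds for finitely many derivatives.
\end{thm}

\section{The Rankin--Selberg series}

\subsection{Smoothed sums}
Up to gamma factors, $L_f(s)$ is the integral of $y^k|f|^2$ against the Eisenstein series at $\infty$, where $k=0$ for Maass forms. By Stirling's formula, the estimates for these integrals in \cite{Good} (holomorphic forms) and \cite[Theorem 4.2]{BR} (Maass forms) give
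\begin{equation}\label{meansq}
\int_{-T}^T|L_f(\tfrac12+it)|^2\,dt\ll T^{2+\epsilon}\qquad\forall T\geq1.
\end{equation}
Let $d\varpi(t)=(4\pi)^{-1/2}e^{-t^2/4}\,dt$, which is a probability measure.

\begin{lem}\label{smooth}
For $X,U\geq1$, we have $\int\Delta(Xe^{t/U})\,d\varpi(t)\ll X^{1/2}U^{1/2+\epsilon}$.
\end{lem}
\begin{proof}
By Mellin inversion,
\[
\int A(Xe^{t/U})\,d\varpi(t)=\frac1{2\pi i}\int_{\Re(s)=2}L_f(s)X^se^{s^2/U^2}\,\frac{ds}s.
\]
In the region $\frac12<\Re(s)\leq2$, $|\Im(s)|\geq1$, the scattering matrix is bounded, and the Maass--Selberg relations bound the $L^2$-norm of the truncated Eisenstein series by $O((\Re(s)-\frac12)^{-1/2})$; see \cite[Chapter 6]{Iwaniec}. Hence $L_f(s)\ll(\Re(s)-\frac12)^{-1/2}e^{\pi|\Im(s)|}$ there, and we may move the contour to $\Re(s)=\frac12$. The residues contribute $\int\cM(Xe^{t/U})\,d\varpi(t)$. The remaining integral is estimated on dyadic ranges by \eqref{meansq} and the Cauchy--Schwarz inequality.
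\end{proof}

Since $A$ is increasing, \eqref{good} follows on applying the lemma at the points $Xe^{\pm(\log X)/U}$ with $U=X^{1/3}$.

\subsection{Proof of Theorem \ref{thm1} assuming Theorem \ref{thm2}}
The usual lift $\phi_0$ of $f$ to $\GaG$ satisfies \eqref{lip}, as $f$ is cuspidal. We have
\[
\phi_0(n_xa_y)=\sqrt y\sum_{m\neq0}c_mW(my)e(mx),
\]
where $W$ is smooth and not identically zero on $(0,\infty)$. After translating $\phi_0$ on the right by a fixed $a_{y_0}$, we may assume that $W(1)\neq0$. Choose $V\in C_c^\infty((0,\infty))$ equal to $1$ near $1$ and supported where $W\neq0$. Let $\kappa$ be the Schwartz function with $\widehat\kappa(-t)=V(t)/W(t)$. Then $\phi(g)=\int\phi_0(gn_s)\kappa(s)\,ds$ satisfies \eqref{lip}, and
\[
\mathcal C_X(t)=\frac1X\sum_{m\geq1}|c_m|^2|V(m/X)|^2e(mt/X).
\]
For a Schwartz function $\psi$, put
\[
\rho_{\psi,Y}(x)=\frac1Y\sum_{m\neq0}|c_m|^2\psi\Big(\frac{x-|m|}Y\Big).
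\]
Let $X$ be large, $x\in[X/4,4X]$, $\alpha=\eta/10$ and $Y_\pm=X^{2/3\pm\alpha}$. For $Y_-\leq Y\leq Y_+$, the number $K=x/Y$ satisfies $K^{3-\eta}\leq x\leq K^{3+\eta}$. Theorem \ref{thm2} therefore shows that
\begin{equation}\label{band}
\rho_{\psi,Y}(x)\ll X^{-3\alpha}\qquad\text{if $\widehat\psi$ is supported in $1\leq|\xi|\leq4$.}
\end{equation}
Here the factor $|V(m/x)|^2$ has been removed using the rapid decay of $\psi$. In the Maass case, the terms with $m<0$ are handled by applying the same argument to $\overline f$.

Now fix a Schwartz function $\psi\geq0$ with $\psi(0)>0$, $\int\psi=1$, and $\widehat\psi$ supported in $[-1,1]$. We multiply $\widehat\psi(Y_-\xi)$ by the partition of unity
\[
1=\widehat\varphi(Y_+\xi)+\sum_{j\geq0}\big(\widehat\varphi(2^{-j-1}Y_+\xi)-\widehat\varphi(2^{-j}Y_+\xi)\big).
\]
The $j$th piece vanishes unless $2^{-j}Y_+\geq Y_-$, and is then covered by \eqref{band} with $Y=2^{-j}Y_+$. Hence $\rho_{\psi,Y_-}(x)=\rho_{\psi_0,Y_+}(x)+O(X^{-2\alpha})$, where $\int\psi_0=1$ and $\psi_0$ lies in a fixed bounded set of Schwartz functions. We evaluate $\rho_{\psi_0,Y_+}(x)$ by \eqref{good} and partial summation, and obtain
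\begin{equation}\label{density}
\rho_{\psi,Y_-}(x)=\cM'(x)+O(X^{-\alpha/2}).
\end{equation}
By positivity, \eqref{density} implies that $A$ increases by $O(Y_-)$ on any interval of length $Y_-$ in $[X/4,4X]$. For $X'\in[X/2,2X]$, it follows that
\[
\int_X^{X'}\rho_{\psi,Y_-}(x)\,dx=\int\big(A(X'-Y_-t)-A(X-Y_-t)\big)\psi(t)\,dt=A(X')-A(X)+O(Y_-).
\]
Integrating \eqref{density} thus gives
\[
\Delta(X')-\Delta(X)\ll|X'-X|X^{-\alpha/2}+Y_-.
\]
We average this over $X'=Xe^{t/U}$ with respect to $\varpi$, where $U=X^{1/3-\alpha/4}$. The range $|t|>U\log2$ is negligible, so Lemma \ref{smooth} gives
\[
\Delta(X)\ll X^{1/2}U^{1/2+\epsilon}+U^{-1}X^{1-\alpha/2}+Y_-\ll X^{\frac23-\frac\alpha8+\epsilon}.
\]
Since $\delta=\alpha/10$, the theorem follows.\qed

\section{Closed horocycles and Euclidean lattices}\label{mainsec}

\subsection{Products of twisted integrals}
We turn to Theorem \ref{thm2}. We may assume that $K$ is large and, since $\mathcal C_X(-t)=\overline{\mathcal C_X(t)}$, that $\omega$ is supported in $[1,4]$. Put
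\[
P=X/K,\qquad g_\sigma=a_{1/P}n_\sigma,\qquad R=K^{1/100},\qquad M=\big\lfloor K^{10^{-8}}\big\rfloor.
\]
Thus $K^{2-\eta}\leq P\leq K^{2+\eta}$, the curve $\Gamma g_\sigma$ has period $P$, and $g_\sigma a_{1/K}=a_{1/X}n_{K\sigma}$. For weights $w_1,w_2$, let $\Psi=F_{w_1}\overline{F_{w_2}}$. From the definitions,
\[
\frac1P\int_0^P\Psi(g_\sigma)\,d\sigma=K\iint\mathcal C_X(K\sigma_1-K\sigma_2)e(K\sigma_2-K\sigma_1)w_1(\sigma_1)\overline{w_2(\sigma_2)}\,d\sigma_1d\sigma_2.
\]
Fix real functions $W_1\in C_c^\infty((\frac12,5))$ and $W_2\in C_c^\infty((0,\frac14))$ with $W_1=1$ on $[1,\frac{17}4]$ and $\int W_2=1$. Then
\[
\omega(\sigma_1-\sigma_2)W_2(\sigma_2)=\int\widehat\omega(\tau)\,W_1(\sigma_1)e(\tau\sigma_1)\,\overline{W_2(\sigma_2)e(\tau\sigma_2)}\,d\tau.
\]
As $\widehat\omega$ decays rapidly, it is enough to prove
\begin{equation}\label{goal}
\frac1P\int_0^P\Psi(g_\sigma)\,d\sigma\ll K^{-\eta}
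\end{equation}
when $w_1,w_2$ are supported in $[\frac12,5]$ and $[0,\frac14]$, respectively, and all their derivatives of order at most $10^9$ are bounded by one. We fix such weights.

For $0\leq i<M$, let $w_{l,i}(\sigma)=w_l(\sigma-10i)$, so that $\Psi(gn_{10i})=F_{w_{1,i}}(g)\overline{F_{w_{2,i}}(g)}$. The local model for this function is
\[
\Psi_i(g,p)=F_{w_{1,i}e_p}(g)\,\overline{F_{w_{2,i}e_p}(g)}.
\]
For $B=10M$ and $|p|\leq2R$, the error in Lemma \ref{model} is $O(K^{-2/5})$. Corollary \ref{adapted} and the invariance of $\mu$ then give
\begin{equation}\label{L3}
\|\Psi_i(\cdot,p)\|_3\ll K^\epsilon\qquad(|p|\leq2R).
\end{equation}
By Lemma \ref{L6} and integration by parts, $\sup_{|p|\leq R}|F_{w_{l,i}e_p}|$ has $L^6$-norm $O(MRK^\epsilon)$. Hence there is a function $\cE$ on $\GaG$ such that, for all $i$ and all $|p|\leq R$,
\begin{equation}\label{err}
|\Psi(gb(p)n_{10i})-\Psi_i(g,p)|\leq\cE(g),\qquad\|\cE\|_6\ll K^{-1/3}.
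\end{equation}

\subsection{A majorant for the closed horocycle}
From now on we represent each point of $\GaG$, measurably, by a matrix $g$ with $\|g\|=\cY(g)$. Let $D\ll(K^2\|g\|)^\eta$ be a common denominator of the vectors in $\Gamma\ve$ of length at most $2\sqrt P\|g\|$. Define
\[
\Lambda_g=\Big\{p\in\RR^2:\ \sqrt P\,g\big(1+\tfrac{p_1}{2K},-\tfrac{p_2}K\big)^{\mathsf T}\in D^{-1}\ZZ^2\Big\}.
\]
This is a translate of the lattice $\cL_g=\theta^{-1}\smatr200{-1}g^{-1}\ZZ^2$, where $\theta=D\sqrt P/K$ satisfies $K^{-\eta}\leq\theta\ll K^{3\eta}\|g\|^\eta$. An ellipse with semi-axes $a,b$ contains $O((1+a)(1+b))$ integer points. Therefore every unit square contains $O(m(g))$ points of $\cL_g$, and $O(m(g))$ points of the dual lattice $\cL_g^*$, where
\[
m(g)=K^{6\eta}\cY(g)^{1+\eta}.
\]
In particular $\operatorname{covol}(\cL_g)^{-1}\ll m(g)$. Fix a smooth function $\chi\geq0$ on $\RR^2$ with integral one, supported in the unit disc.

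\begin{lem}\label{unfold}
For every measurable function $\Phi\geq0$ on $\GaG$,
\[
\frac1P\int_0^P\Phi(g_\sigma)\,d\sigma\ll\frac{K^\eta}{R^2}\int_{\GaG}\sum_{p\in\Lambda_g}\chi(p/R)\,\Phi(gb(p))\,d\mu(g).
\]
\end{lem}
\begin{proof}
The set of $p$ with $|p|\leq R$ and $\sqrt P\,gb(p)\ve\in\Gamma\ve$ depends only on $\Gamma g$, and is contained in $\Lambda_g$. We restrict the sum to this set and unfold. The result is an integral over those $g\in\smatr1\ZZ01\backslash G$ for which $gb(p)\ve=P^{-1/2}\ve$ for some $|p|\leq R$. These are the points $g=g_\sigma b(p)^{-1}$ with $0\leq\sigma<P$, and Haar measure is $\asymp K^{-2}\,d\sigma\,dp$ in these coordinates. The restricted integral is thus $\asymp R^2K^{-2}\int_0^P\Phi(g_\sigma)\,d\sigma$. Finally, $K^2/P\leq K^\eta$.
\end{proof}

Let $A_ip=(p_1+20ip_2,p_2)$, and let $m_i(g)$ be the number of $l\in\cL_g$ with $A_il\in[-1,1]^2$.

\begin{lem}\label{sample}
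For $1\leq q\leq2$ and $0\leq i<M$,
\[
\sum_{p\in\Lambda_g,\,|p|\leq R}|\Psi_i(g,p)|^q\ll m_i(g)\int_{|p|\leq2R}|\Psi_i(g,p)|^q\,dp+m(g).
\]
Moreover, $m_0\ll m$ and $\sum_im_i^3\ll m^3M^{7/2}$.
\end{lem}
\begin{proof}
The Fourier transform of $\Psi_i(g,\cdot)$ is supported where $|\zeta_1|\leq5$ and $|\zeta_2-20i\zeta_1|\leq25$. Hence $\Psi_i=\Psi_i*(\kappa\circ A_i)$ for a fixed Schwartz function $\kappa$, and so $|\Psi_i|^q\ll|\Psi_i|^q*|\kappa\circ A_i|$. A unit square contains at most $m_i$ points of $A_i\Lambda_g$, whence
\[
\sum_{p\in\Lambda_g}|\kappa(A_i(p-p'))|\ll m_i\qquad\forall p'\in\RR^2.
\]
This bounds the contribution of $|p'|\leq2R$ to the convolution. The rest contributes $O(m)$, since $|\Psi_i|\ll K$ and $|A_i(p-p')|\gg R/M$ there.

It is clear that $m_0\ll m$. Every $l$ counted by some $m_i$ has $|l_2|\leq1$ and $|l_1|\leq21M$, so there are $O(mM)$ such points. Of these, $O(m\sqrt M)$ have $|l_1|\leq\sqrt M$. Each of the others has $|l_2|\gg M^{-1/2}$, and is therefore counted for $O(\sqrt M)$ values of $i$. Thus $m_i\ll mM$ and $\sum_im_i\ll mM^{3/2}$, which gives the last claim.
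\end{proof}

\subsection{Products of two different translates}
Fix $i\neq j$ in $\{0,\ldots,M-1\}$, and let
\[
I_1=10i+[\tfrac12,5],\quad I_2=10i+[0,\tfrac14],\quad I_3=10j+[\tfrac12,5],\quad I_4=10j+[0,\tfrac14].
\]
Given bounded functions $f_l$ supported in $I_l$, we push the measure $\prod_{l=1}^4f_l(\sigma_l)\,d\sigma_l$ forward under the map
\begin{equation}\label{zeta}
\zeta_1=\sigma_1-\sigma_2-\sigma_3+\sigma_4,\qquad\zeta_2=\sigma_1^2-\sigma_2^2-\sigma_3^2+\sigma_4^2.
\end{equation}
The image is supported in a rectangle $\mathcal Q$ with sides $O(1)$ and $O(M)$. Its density is
\[
T_\zeta(f_1,\ldots,f_4)=\iint f_1(\sigma_1)f_2(\sigma_2)f_3(\sigma_3)f_4(\sigma_4)\,\frac{d\sigma_1\,d\sigma_2}{2(\sigma_3-\sigma_4)},
\]
where $\sigma_3,\sigma_4$ are determined from $\sigma_1,\sigma_2,\zeta$ by \eqref{zeta}. On the support of the integrand, the map $(\sigma_1,\sigma_2)\mapsto(\sigma_3,\sigma_4)$ is injective, with Jacobian $(\sigma_1-\sigma_2)/(\sigma_3-\sigma_4)\asymp1$. The Cauchy--Schwarz inequality therefore gives
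\begin{equation}\label{Ttriv}
\sup_\zeta|T_\zeta(f_1,\ldots,f_4)|\ll\prod_{l=1}^4\|f_l\|_{L^2(\RR)}.
\end{equation}
We can do better unless $f_1$ correlates locally with linear phases. Fix $\psi_1\in C_c^\infty(\RR)$ equal to $1$ on $[-1,2]$, and put
\[
\cN_hf_1(x)=\sup_{\tau\in\RR}\Big|\frac1h\int f_1(t)\psi_1\Big(\frac{t-x}h\Big)e(-\tau t)\,dt\Big|.
\]

\begin{prop}\label{quad}
Let $M^2\leq S\leq\lambda^{1/104}$ and $h=S/\lambda$. Suppose that each $f_l$ is supported in $I_l$, is bounded by $O(1)$, and has Lipschitz constant $O(\lambda)$. Then
\[
\sup_\zeta|T_\zeta(f_1,\ldots,f_4)|^4\ll\frac1S+\int_\RR\cN_hf_1(x)\,dx.
\]
\end{prop}

The proof involves no automorphic theory, and is given in Appendix \ref{AppA}.

\begin{lem}\label{offdiag}
For $i\neq j$ there is a function $\mathcal T_{ij}$ on $\GaG$ with $\|\mathcal T_{ij}\|_1\ll K^\epsilon M^{-1}$ such that
\[
\frac1{R^2}\Big|\sum_{p\in\Lambda_g}\chi(p/R)\Psi_i(g,p)\overline{\Psi_j(g,p)}\Big|\leq m(g)^2\,\mathcal T_{ij}(g).
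\]
\end{lem}
\begin{proof}
Let $\lambda=M^2R$, $H=M^{12}$, $S=H^{126}$ and $h=S/\lambda$. These parameters satisfy the conditions of Proposition \ref{quad}. Put $\varphi_\lambda(t)=\lambda\varphi(\lambda t)$ and $v=v_g=\lambda^{-1/2}u_g*\varphi_\lambda$, and let
\[
(f_1,f_2,f_3,f_4)=\big(vw_{1,i},\ \overline{vw_{2,i}},\ \overline{vw_{1,j}},\ vw_{2,j}\big).
\]

\emph{Step 1: Poisson summation.} Let $w$ be one of the four weights, and let $|p|\leq R$. The derivative of $we_p$ of order $r=10^9$ is $O((MR)^r)$, and all moments of $\varphi$ of positive order vanish. By Taylor's formula, $(we_p)*\varphi_\lambda-we_p$ has $L^1$-norm $O(M^{-r})$. Consequently $F_{we_p}(g)=\lambda^{1/2}\int vwe_p\,d\sigma+O(K^{-9})$, and
\[
\Psi_i(g,p)\overline{\Psi_j(g,p)}=\lambda^2\int_{\mathcal Q}T_\zeta(f_1,\ldots,f_4)e(p\cdot\zeta)\,d\zeta+O(K^{-7}).
\]
Every translate of $\mathcal Q$ contains $O(mM)$ points of $\cL_g^*$. Poisson summation thus gives
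\[
\int_{\mathcal Q}\Big|\sum_{p\in\Lambda_g}\chi(p/R)e(p\cdot\zeta)\Big|\,d\zeta\leq\frac{R^2}{\operatorname{covol}(\cL_g)}\sum_{\xi\in\cL_g^*}\int_{\mathcal Q}|\widehat\chi(R(\xi-\zeta))|\,d\zeta\ll m^2M.
\]
As $\lambda^2/R^2=M^4$, it remains to prove that
\begin{equation}\label{Tgoal}
\int_{\GaG}\sup_\zeta|T_\zeta(f_1,\ldots,f_4)|\,d\mu\ll K^\epsilon H^{-1/2}.
\end{equation}

\emph{Step 2: local Fourier coefficients.} Fix $x$, write $\tilde\psi(t)=w_{1,i}(t)\psi_1((t-x)/h)$, and let
\[
\Xi(\tau)=\frac1h\int v(t)\tilde\psi(t)e(-\tau(t-x))\,dt=\frac{e(\tau x)}{h\sqrt\lambda}\int u_g(t)W_\tau(t)e(-\tau t)\,dt,
\]
where $\widehat{W_\tau}(\xi)=\widehat{\tilde\psi}(\xi)\,\widehat\varphi((\xi-\tau)/\lambda)$. Since $\lambda\geq1/h$, the function $(1+|\tau|/\lambda)^2W_\tau$ is adapted to the scale $h$. Using Corollary \ref{adapted} for $|\tau|\leq K/2$, and the bound $u_g\ll K^{1/2}$ otherwise, we get
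\[
\|\Xi(\tau)\|_6\ll K^\epsilon S^{-1/2}(1+|\tau|/\lambda)^{-1}.
\]
The same bound holds for $h^{-1}\Xi'(\tau)$, which has the same form with $-2\pi it\psi_1(t)$ in place of $\psi_1(t)$. Now $\sup|\Xi|^6\leq6\int|\Xi|^5|\Xi'|\,d\tau$, so H\"older's inequality gives
\begin{equation}\label{Nbound}
\|\cN_hf_1(x)\|_6\ll K^\epsilon(S^{-3}h\lambda)^{1/6}=K^\epsilon S^{-1/3}.
\end{equation}

\emph{Step 3: truncation.} By Corollary \ref{adapted}, $\|v^{(r)}(\sigma)\|_6\ll K^\epsilon\lambda^r$ for $r=0,1,2$. It follows that
\[
v^\sharp(\sigma)=\sup_{|t-\sigma|\leq1/\lambda}\big(|v(t)|+\lambda^{-1}|v'(t)|\big)\qquad\text{satisfies}\qquad\|v^\sharp(\sigma)\|_6\ll K^\epsilon.
\]
Let $H_1=H^7$ and $H_2=H_3=H_4=H$, and define
\[
\tilde f_l(\sigma)=f_l(\sigma)\max\big\{0,\,1-\lambda\operatorname{dist}(\sigma,\{v^\sharp\leq H_l\})\big\}.
\]
Then $\tilde f_l\ll H_l$, and $\tilde f_l$ has Lipschitz constant $O(H_l\lambda)$. Also $f_l-\tilde f_l\ll v^\sharp1_{\{v^\sharp>H_l\}}$, so for each $\sigma$,
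\[
\|(f_l-\tilde f_l)(\sigma)\|_4\ll K^\epsilon H_l^{-1/2},\qquad\|(f_1-\tilde f_1)(\sigma)\|_1\ll K^\epsilon H_1^{-5}.
\]
By the first bound, \eqref{Ttriv} and H\"older's inequality, replacing every $f_l$ by $\tilde f_l$ changes the left-hand side of \eqref{Tgoal} by $O(K^\epsilon H^{-1/2})$. By the second bound and \eqref{Nbound},
\[
\int_{\GaG}\int_\RR\cN_h\tilde f_1(x)\,dx\,d\mu\ll K^\epsilon(S^{-1/3}+H_1^{-5}).
\]
Proposition \ref{quad}, applied to the functions $\tilde f_l/H_l$, now yields
\[
\int_{\GaG}\sup_\zeta|T_\zeta(\tilde f_1,\ldots,\tilde f_4)|\,d\mu\ll K^\epsilon H^{10}\big(S^{-1/3}+H_1^{-6}\big)^{1/4}.
\]
Since $S^{-1/3}=H_1^{-6}=H^{-42}$, this proves \eqref{Tgoal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We must prove \eqref{goal}. By periodicity, we may replace $\Psi$ there by
\[
\Psi^*(g)=\frac1M\sum_{i=0}^{M-1}\Psi(gn_{10i}).
\]
Let $Z=K^{40\eta}$. We first remove the set $\mathcal B=\{\sigma\in[0,P]:\cY(g_\sigma)>Z\}$. Since $\|b(p)^{\pm1}\|\leq2$ for $|p|\leq R$, Lemma \ref{unfold} and \eqref{height} give
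\[
\frac{|\mathcal B|}P\ll K^\eta\int_{\cY>Z/2}m\,d\mu\ll K^{7\eta}Z^{-1+\eta}\ll K^{-32\eta}.
\]
Next we combine Lemma \ref{unfold}, \eqref{err}, and Lemma \ref{sample} with $i=0$ and $q=\frac43$. By \eqref{L3} and H\"older's inequality with exponents $\frac95$ and $\frac94$,
\[
\frac1P\int_0^P|\Psi(g_\sigma)|^{4/3}\,d\sigma\ll K^{\eta+\epsilon}\|m\|_{9/5}\ll K^{8\eta}.
\]
By periodicity and convexity, the same bound holds for $\Psi^*$. Hence
\begin{equation}\label{cusp}
\frac1P\int_{\mathcal B}|\Psi^*(g_\sigma)|\,d\sigma\ll(K^{-32\eta})^{1/4}(K^{8\eta})^{3/4}=K^{-2\eta}.
\end{equation}

On the set $\{\cY\leq2Z\}$ we have $m\ll K^{50\eta}$. By the Cauchy--Schwarz inequality, Lemma \ref{unfold} and \eqref{err},
\begin{multline*}
\Big|\frac1P\int_{[0,P]\setminus\mathcal B}\Psi^*(g_\sigma)\,d\sigma\Big|^2\\
\ll\frac{K^\eta}{M^2R^2}\sum_{i,j}\int_{\cY\leq2Z}\sum_{p\in\Lambda_g}\chi(p/R)\Psi_i(g,p)\overline{\Psi_j(g,p)}\,d\mu(g)+K^{-1/2}.
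\end{multline*}
By Lemma \ref{offdiag}, the terms with $i\neq j$ contribute $O(K^{101\eta+\epsilon}M^{-1})$. For the terms with $i=j$ we use Lemma \ref{sample} with $q=2$, followed by \eqref{L3} and H\"older's inequality in $(g,i)$ with exponents $3$ and $\frac32$. Their contribution is
\[
\ll K^{\eta+\epsilon}M^{-2}\big(K^{150\eta}M^{7/2}\big)^{1/3}M^{2/3}=K^{51\eta+\epsilon}M^{-1/6}.
\]
Since $M\asymp K^{1000\eta}$, both contributions are $O(K^{-2\eta})$. Together with \eqref{cusp}, this proves \eqref{goal}.\qed

\appendix

\section{A quadrilinear estimate}\label{AppA}
Here we prove Proposition \ref{quad}. By \eqref{Ttriv} we may assume that $S$ is large. Fix $\zeta$, and put
\[
\Theta=S^{49},\qquad\ell=S^{50}h=S^{51}/\lambda.
\]
Each of $M\ell$, $M\lambda\ell^2$ and $\Theta h/\ell$ is then at most $1/S$. We write $x=\sigma_1$ and $y=\sigma_2$, and regard $\sigma_3,\sigma_4$ as functions of $(x,y)$.

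\subsection{Linearization and differencing}
Let $\mathcal U$ be the set of $(x,y)$ for which each $\sigma_l$ is within $\frac1{20}$ of $I_l$. Differentiating \eqref{zeta} gives
\[
\nabla\sigma_3=\frac{(x-\sigma_4,\ \sigma_4-y)}{\sigma_3-\sigma_4},\qquad\nabla\sigma_4=\frac{(x-\sigma_3,\ \sigma_3-y)}{\sigma_3-\sigma_4}.
\]
Within distance $2\ell$ of $\mathcal U$ we have $\sigma_3-\sigma_4=x-y-\zeta_1\asymp1$, and the first and second derivatives of $\sigma_3,\sigma_4$ are $O(M)$. Because $i\neq j$, the ratios
\[
\rho=\frac{x-\sigma_4}{y-\sigma_4},\qquad\kappa=\frac{x-\sigma_3}{y-\sigma_3}
\]
are positive and $\asymp1$ on $\mathcal U$.

Fix a smooth $\vartheta\geq0$ with integral one, supported in $[-1,1]$. We average the integrand of $T_\zeta$ over translations by $\ell(\xi_1,\xi_2)$, with weight $\vartheta(\xi_1)\vartheta(\xi_2)$. We then replace $\sigma_3,\sigma_4$ by their linear Taylor polynomials and freeze the denominator, at a cost of $O(M\lambda\ell^2+\ell)$. This gives
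\begin{equation}\label{local}
|T_\zeta|\ll\iint_{\mathcal U}|T_{x,y}|\,dx\,dy+S^{-1},
\end{equation}
where
\[
T_{x,y}=\iint\vartheta(\xi_1)\vartheta(\xi_2)f_1(x+\ell\xi_1)f_2(y+\ell\xi_2)G_3(\rho\xi_1-\xi_2)G_4(\kappa\xi_1-\xi_2)\,d\xi_1d\xi_2.
\]
Here $G_3,G_4$ are functions of size $O(1)$ which depend on $(x,y)$.

For $l=1,2$, define
\[
q_l^{s,x}(\xi)=\vartheta(\xi)f_l(x+\ell\xi+s)\overline{f_l(x+\ell\xi)}.
\]
For $0\leq s\leq h$, the translation of $(\xi_1,\xi_2)$ by $(s/\ell)(1,\kappa)$ fixes the argument of $G_4$ and changes the cutoffs by $O(h/\ell)$. We average over these translations and remove $G_4$ by the Cauchy--Schwarz inequality. This yields
\[
|T_{x,y}|^2\ll\frac1h\int_{-h}^h\Big|\iint q_1^{s,x}(\xi_1)\,q_2^{\kappa s,y}(\xi_2)\,G^s(\rho\xi_1-\xi_2)\,d\xi_1d\xi_2\Big|\,ds+\frac h\ell,
\]
with $G^s\ll1$. The function $t\mapsto\int q_1^{s,x}(\xi)q_2^{\kappa s,y}(\rho\xi-t)\,d\xi$ has bounded support, so the double integral is bounded by a constant times its $L^2$-norm. By Plancherel's theorem,
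\begin{equation}\label{fourth}
|T_{x,y}|^4\ll\frac1h\int_{-h}^h\int_\RR\big|\widehat{q_1^{s,x}}(\tau)\big|^2\big|\widehat{q_2^{\kappa s,y}}(-\tau/\rho)\big|^2\,d\tau\,ds+\frac1S.
\end{equation}
We integrate this over $\mathcal U$, and treat the ranges $|\tau|\leq\Theta$ and $|\tau|>\Theta$ separately.

\subsection{Low frequencies}
For $|\tau|\leq\Theta$ we bound the second factor in \eqref{fourth} by $O(1)$. Averaging a function over translations in $[0,h/\ell]$ multiplies its Fourier transform by a factor of modulus at least $\frac12$ in this range. Therefore
\[
\int_{|\tau|\leq\Theta}\big|\widehat{q_1^{s,x}}(\tau)\big|^2d\tau\ll\int_{-1}^1\Big|\frac1h\int_{x+\ell\xi}^{x+\ell\xi+h}f_1(t+s)\overline{f_1(t)}\,dt\Big|^2d\xi+\frac1S.
\]
Put $x'=x+\ell\xi$. For $|s|\leq h$, we may insert the factor $\psi_1((t+s-x')/h)$ in the inner integral without changing it. Plancherel's theorem in $s$ then gives
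\[
\frac1h\int_{-h}^h\Big|\frac1h\int_{x'}^{x'+h}f_1(t+s)\overline{f_1(t)}\,dt\Big|^2ds\leq\cN_hf_1(x')^2\cdot\frac1h\int_{x'}^{x'+h}|f_1(t)|^2dt\ll\cN_hf_1(x').
\]
The low frequencies thus contribute $O(S^{-1}+\int\cN_hf_1)$.

\subsection{High frequencies}
Let $C\geq1$ be an absolute upper bound for $\kappa$. For $n\in\ZZ$ and $l=1,2$, put
\[
\nu_l(x,n)=\sup_{|s|\leq Ch}\ \sup_{|\tau-n|\leq1}\big|\widehat{q_l^{s,x}}(\tau)\big|^2.
\]
If $q$ is supported in $[-1,1]$, then $\sum_n\sup_{|\tau-n|\leq1}|\widehat q(\tau)|^2\ll\int|q|^2$, by Sobolev's inequality on unit intervals. We have $q_l^{s,x}\ll1$ and $\partial_sq_l^{s,x}\ll\lambda$ almost everywhere. Dividing the range of $s$ into $O(S)$ intervals of length $1/\lambda$, and integrating $\partial_sq_l^{s,x}$ over each, we find that
\begin{equation}\label{mass}
\sum_{n\in\ZZ}\nu_l(x,n)\ll S\qquad\forall x\in\RR.
\end{equation}

Let $\mathcal V_l$ be the product of the $\frac1{20}$-neighbourhood of $I_l$ with $\ZZ$, equipped with the measure $\nu_l(x,n)\,dx$. Its mass is $O(S)$. Call a pair $((x,n),(y,r))\in\mathcal V_1\times\mathcal V_2$ an \emph{edge} if
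\[
(x,y)\in\mathcal U,\qquad|n|\geq\Theta-1,\qquad|n+\rho(x,y)r|\leq1+\rho(x,y).
\]
The high frequencies contribute $O(E)$, where $E$ is the measure of the set of edges. Two applications of the Cauchy--Schwarz inequality give $E^4\ll S^4E_4$. Here $E_4$ is the measure of the set of quadruples $(x,n),(x',n')\in\mathcal V_1$, $(y,r),(y',r')\in\mathcal V_2$ for which all four pairs are edges. On an edge we have $\rho(x,y)=-\frac nr(1+O(\Theta^{-1}))$, so every such quadruple satisfies
\begin{equation}\label{cross}
\rho(x,y)\rho(x',y')=\rho(x,y')\rho(x',y)\big(1+O(\Theta^{-1})\big).
\end{equation}

Solving \eqref{zeta} for $\sigma_4$ shows that
\begin{align*}
2(\sigma_3-\sigma_4)(y-\sigma_4)&=\zeta_1^2+\zeta_2-2\zeta_1x=:Q_0(x),\\
2(\sigma_3-\sigma_4)(x-\sigma_4)&=2(x-y)(x-y-\zeta_1)+Q_0(x)=:Q(x,y).
\end{align*}
Thus $\rho(x,y)=Q(x,y)/Q_0(x)$, and $Q\ll M$ on $\mathcal U$. The factors $Q_0$ cancel in \eqref{cross}, leaving
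\[
Q(x,y)Q(x',y')-Q(x,y')Q(x',y)\ll M^2/\Theta.
\]
On each line in the direction $(x,y,x',y')=(1,0,0,1)$, the left-hand side is a quartic polynomial with leading coefficient $4$, whatever the value of $\zeta$. The inequality can hold only within $O((M^2/\Theta)^{1/4})$ of one of its roots. It therefore confines $(x,y,x',y')$ to a set of measure $O((M^2/\Theta)^{1/4})=O(S^{-12})$. By \eqref{mass} we get $E_4\ll S^{-8}$, and so $E\ll S^{-1}$.

We have shown that $\iint_{\mathcal U}|T_{x,y}|^4\,dx\,dy\ll S^{-1}+\int\cN_hf_1$. The proposition follows from \eqref{local} and H\"older's inequality.\qed

\section{Non-arithmetic lattices with small denominators}\label{AppB}
We prove Proposition \ref{examples} by twisting a congruence surface along a closed geodesic with a wide collar. The matrices
\[
\gamma_0=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad\tau=\frac{3I+7\gamma_0}{11}=\frac1{11}\begin{pmatrix}17&7\\7&10\end{pmatrix}
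\]
are hyperbolic elements of $G$. They have a common axis $\mathcal A$, which crosses the imaginary axis at $i$. For a prime $q>11$, let $\Gamma_q=\pm\langle\gamma_0\rangle\Gamma(q)$, where $\Gamma(q)$ is the principal congruence subgroup. Every $\Gamma_q$-conjugate of $\gamma_0$ is congruent to $\gamma_0$ modulo $q$.

Put $W=5/\eta$. Let $\mathcal K\subset\HH$ be a compact set containing the segment $[i/2,2i]$ and the $W$-neighbourhood of a period of $\mathcal A$. Only finitely many $\SL(2,\ZZ)$-conjugates of $\gamma_0$ have an axis which meets $\mathcal K$. For large $q$, the only one of them congruent to $\gamma_0$ modulo $q$ is $\gamma_0$ itself. Hence distinct geodesics in $\Gamma_q\mathcal A$ are at distance at least $W$, and no element of $\Gamma_q$ reverses $\mathcal A$. All $\SL(2,\ZZ)$-translates of $\mathcal A$ are semicircles of radius at most $\sqrt5/2$, and their union is invariant under $z\mapsto-1/z$. They can therefore meet the imaginary axis only in $[i/2,2i]$, so $\mathcal A$ is the only member of $\Gamma_q\mathcal A$ which meets it.

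Let $\Omega$ be the component of $\HH\setminus\Gamma_q\mathcal A$ containing $2i$. Perform the Fenchel--Nielsen twist along $\Gamma_q\mathcal A$ through the translation length of $\tau$, keeping $\Omega$ fixed. This produces a lattice $\Gamma'$ of the same covolume, and an isomorphism
\[
\varrho:\Gamma_q\to\Gamma',\qquad\varrho(\gamma)=\tau_1\cdots\tau_r\gamma.
\]
Here $r$ is the number of geodesics in $\Gamma_q\mathcal A$ separating $\Omega$ from $\gamma\Omega$, and each $\tau_l$ is a $\Gamma_q$-conjugate of $\tau^{\pm1}$. In particular, $11^r\varrho(\gamma)$ is an integer matrix.

The twist is an isometry on each complementary component. The points $2i$ and $\varrho(\gamma)\cdot2i$ are thus separated by $r$ geodesics, consecutive ones being at distance at least $W$. It follows that $(r-1)W\leq2\log\|\varrho(\gamma)\|+O(1)$, and hence $11^r\ll\|\varrho(\gamma)\|^\eta$. The stabilizer of $\infty$ is unchanged by the twist. After multiplying on the right by an element of this stabilizer, we see that each $\vv\in\Gamma'\ve$ is the first column of an element of $\Gamma'$ of norm $O_q(|\vv|)$. Once the width of the cusp has been rescaled as in the introduction, $\Gamma'$ therefore has small denominators.

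Finally, $\varrho$ fixes $\smatr1q01$. It conjugates $\smatr10q1$ by $\tau^{\pm1}$, since this matrix preserves the component adjacent to $\Omega$ across $\mathcal A$. The product of the two images has trace $2+(10q/11)^2$ or $2+(17q/11)^2$. Neither is an algebraic integer, so $\Gamma'$ is not arithmetic. The covolume tends to infinity with $q$, which gives infinitely many non-conjugate examples.\qed

\end{document}
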